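\documentclass[11pt]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Img}{Im}
\DeclareMathOperator{\A}{A}
\DeclareMathOperator*{\colim}{colim}

\newcommand\CF{{\mathcal F}}
\newcommand\CG{{\mathcal G}}
\newcommand\CK{{\mathcal K}}
\newcommand\CO{{\mathcal O}}
\newcommand\CP{{\mathcal P}}
\newcommand\CS{{\mathcal S}}
\newcommand\CT{{\mathcal T}}
\newcommand\F{{\mathbb F}}
\newcommand\N{{\mathbb N}}
\newcommand\Z{{\mathbb Z}}

\begin{document}

\title[Failure of the Gabriel--Popescu theorem]{The Gabriel--Popescu theorem
fails for well generated triangulated categories}
\author{Claude}
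\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that a well generated triangulated category need not be a
localization of a compactly generated one. More precisely, for every regular
cardinal $\kappa$ there is a well $\kappa^+$--generated category which is not
a localization of any well $\kappa$--generated category. The same obstruction
gives a countable triangulated category with split idempotents which is not
the category of compact objects of any triangulated category with coproducts.
We also exhibit two inequivalent compactly generated algebraic triangulated
categories whose subcategories of compact objects are equivalent.
\end{abstract}
\maketitle

\section*{Introduction}

A localization of a compactly generated triangulated category is usually not
compactly generated. Neeman's well generated categories \cite{N} repair this
defect: they are stable under localization at a set of objects, and they
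still satisfy Brown representability. They play the part of Grothendieck
categories among triangulated categories. Modoi \cite{M} showed that the
abelianization $\A(\CT)$ of such a category is controlled by a chain of
locally presentable subcategories $\A_\kappa(\CT)$, one for each regular
cardinal, and deduced Brown representability from Freyd's adjoint functor
theorem. On the abelian side, the Gabriel--Popescu theorem says that every
Grothendieck category is a localization of a module category. This leads to a
basic question: {\em is every well generated triangulated category a
localization of a compactly generated one?} If it were so, Neeman's
definition would characterize these localizations, and the representability
theorem would follow formally from the compact case, with no need for higher
cardinals.

The answer is yes for algebraic categories, by Porta \cite{P}, for
topological ones, by Heider \cite{H}, and for presentable stable
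$\infty$--categories \cite[Proposition 1.4.4.9]{L}. All these proofs build
the compactly generated category out of an enhancement. Triangulated
categories without enhancement were found by Muro, Schwede and Strickland
\cite{MSS} and by Rizzardo and Van den Bergh \cite{RV}. But the lack of an
enhancement is not in itself an obstruction: the example in \cite{MSS}
consists of the compact objects of a compactly generated category.

We prove that the answer is no, and that no cardinal can be dispensed with.
{\em For every regular cardinal $\kappa$ there is a well
$\kappa^+$--generated triangulated category which is not a localization of
any well $\kappa$--generated one} (Corollary \ref{hierarchy}).

The method also settles the existence and the uniqueness of a triangulated
category with prescribed compact objects. {\em There is a countable
triangulated category with split idempotents which does not occur as a
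category of compact objects}, and a similar statement holds for
$\kappa$--compact objects (Theorem \ref{noind}). Moreover, {\em there are two
inequivalent compactly generated algebraic triangulated categories with
equivalent subcategories of compact objects} (Theorem \ref{nounique}). We
know of no earlier examples of any of these three kinds. For spectra the
uniqueness problem is Margolis's conjecture \cite{Ma}, which holds modulo
phantom maps \cite{Ma,CS} and in the presence of a model \cite{Sw}; see
\cite{CNS} for recent generalizations. We do not decide that conjecture. Our
example shows that it is not an instance of a general fact about compactly
generated categories.

In the first section we spread the triangulation of \cite{MSS} over a
complete Boolean algebra. Its triangles lift vector spaces over $\F_2$ to
free modules over $\Z/4$, in a functorial way. In the second section we prove
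the main theorem. If a small object survived a localization onto one of our
examples, we could glue copies of it along a tree, and at a generic node of
the tree the triangles would lift the Fano plane to $\Z/4$, which is
impossible. The third section deals with compact objects.

We work in set theory with choice. Localization means Verdier quotient by a
localizing subcategory, up to triangulated equivalence. This includes every
triangulated functor having a fully faithful right adjoint. Throughout,
$\kappa$ is an infinite regular cardinal, and a $\kappa$--coproduct has fewer
than $\kappa$ summands. An object is {\em$\kappa$--small} if every map from
it to a coproduct factors through a $\kappa$--subcoproduct. Following
\cite{K,M}, a triangulated category with coproducts is {\em well
$\kappa$--generated} if it has a set of $\kappa$--small objects, closed under
suspensions and desuspensions, which detects nonzero objects and is {\em
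perfect}. The last word means that the class of maps inducing surjections
under $\Hom(s,-)$, for all $s$ in the set, is closed under coproducts. Such a
set lies in no proper localizing subcategory \cite[Theorem 8.3.3]{N}. For
$\kappa=\aleph_0$ we get the compactly generated categories.

\section{Exotic triangulations over Boolean algebras}

For parallel maps in an additive category, write $f\equiv g$ if $f-g$ is
twice a map. We call an additive category $\CP$ {\em exotic} if its
idempotents split and the following conditions hold:
\begin{itemize}
\item[E1.] In every group $\CP(X,Y)$ the kernel of multiplication by $2$
equals its image.
\item[E2.] For every map $f$ there is a map $g$ with $fgf\equiv f$.
\end{itemize}
In particular $4=0$ in $\CP$. Hence idempotents lift modulo $2$, and a map
which is invertible modulo $2$ is invertible. A map is {\em split} if it is
isomorphic to the direct sum of an identity map and a zero map.

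\begin{lemma}\label{normal}
In an exotic category every map $f$ is congruent to a split map, and is
isomorphic to a direct sum $1_U\oplus(2\cdot1_X)\oplus0$.
\end{lemma}

\begin{proof}
Choose $g$ as in E2, and idempotents $e\equiv gf$ and $e'\equiv fg$. The map
$e'fe:\Img e\to\Img e'$ has the inverse $ege'$ modulo $2$, so it is
invertible. Since $f\equiv e'fe$, the first claim follows. Row and column
operations now give $f\cong1_U\oplus2f'$ for some $f'$, and we may replace
$f'$ by a split map congruent to it.
\end{proof}

We take the identity functor as suspension. A candidate triangle is then a
$\Z/3$--graded complex
\[\Delta=\bigl(X_0\xrightarrow{d}X_1\xrightarrow{d}X_2\xrightarrow{d}X_0\bigr).\]
Since idempotents split, the contractible ones are the finite direct sums of
{\em elementary} ones, that is, of rotations of $Z\xrightarrow{1}Z\to0\to Z$.
Put
\[E(X)=\bigl(X\xrightarrow{2}X\xrightarrow{2}X\xrightarrow{2}X\bigr),\]
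and call $\Delta$ a {\em triangle} if $\Delta\cong E(X)\oplus C$ with $C$
contractible. The next result is due to Muro, Schwede and Strickland
\cite{MSS} for finitely generated free $\Z/4$--modules. We repeat their
argument in the generality we need.

\begin{proposition}\label{triang}
Every exotic category is triangulated by these triangles. Every additive
functor between exotic categories is triangulated.
\end{proposition}

\begin{proof}
Triangles are closed under rotation because $-2=2$, and every map begins a
triangle by Lemma \ref{normal}. By \cite[Sections 1.3 and 1.4]{N} it remains
to show that a commutative square $(\phi_0,\phi_1)$ between the first maps of
two triangles $E(X)\oplus C$ and $E(X')\oplus C'$ extends to a morphism whose
mapping cone is a triangle. We extend each component of the square
separately.

By E1, the functors $\CP(Z,-)$ and $\CP(-,Z)$ send triangles to exact
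complexes. Suppose that the source of the component is elementary. If it is
concentrated in degrees $0,1$, take $\phi_2=0$; in degrees $1,2$, take
$\phi_2=d\phi_1$; in degrees $2,0$, use exactness to solve $d\phi_2=\phi_0$.
Elementary targets are treated dually. All the morphisms obtained so far are
null--homotopic.

For the component from $E(X)$ to $E(X')$ we have $2\phi_0=2\phi_1$. Thus
$\phi_0=\iota+2a$ and $\phi_1=\iota+2b$, with $\iota$ split. Put
$\phi_2=\iota+2a+2b$. Then $\phi_i-\iota=2s_{i-1}+2s_i$ for
$(s_0,s_1,s_2)=(0,b,a)$, so this component is homotopic to $E(\iota)$.

Homotopic morphisms have isomorphic cones, so the cone of the whole morphism
is that of $E(\iota)\oplus0$. As $\iota$ is split, it is a sum of contractible
complexes and complexes of the form $E(Y)$. The last assertion is clear.
\end{proof}

Let $B$ be a complete Boolean algebra, and let $\CG_B$ be the Grothendieck
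category of sheaves of $\Z/4$--modules on $B$, where a family covers its
join. Denote by $\CO$ the constant sheaf $\Z/4$. For $b\in B$ let $M|_b$ be
the sheaf $a\mapsto M(a\wedge b)$. There is a natural decomposition
$M=M|_b\oplus M|_{\neg b}$, so $M\mapsto M|_b$ preserves coproducts. Every
cover is refined by an {\em antichain}, that is, a family of pairwise
disjoint nonzero elements. Therefore epimorphisms of sheaves are surjective
on sections, and the sheaves $\CO|_b$ are projective. We define the full
subcategory
\[\CT_B=\{X\in\CG_B\mid X\xrightarrow{2}X\xrightarrow{2}X\text{ is exact}\}.\]
It is closed under coproducts, summands and filtered colimits. Note that
$X\in\CT_B$ and $2X=0$ imply $X=0$.

\begin{lemma}\label{tb}
The objects of $\CT_B$ are the coproducts of sheaves $\CO|_b$. For
$X,Y\in\CT_B$ we have
\[\CT_B(X,Y)/2\cong\CG_B(X/2,Y/2),\]
and the category $\CT_B$ is exotic.
\end{lemma}

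\begin{proof}
First let $M$ be a sheaf with $2M=0$. Choose a maximal independent family of
nonzero subsheaves of the form $(\CO/2)|_b$, with sum $N$. If $M/N\neq0$,
then a nonzero section of $M/N$, with support $b$, generates a copy of
$(\CO/2)|_b$. Lifting the section to $M$ contradicts maximality. Thus $M$ is
a coproduct of sheaves $(\CO/2)|_b$. In particular every sheaf of
$\F_2$--vector spaces is projective among such sheaves, and all maps between
them are split.

For $X\in\CT_B$, such a decomposition of $X/2$ lifts to a map
$P=\coprod_i\CO|_{b_i}\to X$ which is invertible modulo $2$. Since
$2P\cong P/2$ and $2X\cong X/2$, it is an isomorphism. Hence $X$ is
projective in $\CG_B$. This gives E1 and the displayed formula, and then E2
follows from the first paragraph.
\end{proof}

Call $b\in B$ {\em$\kappa$--narrow} if all antichains below $b$ have fewer
than $\kappa$ elements. Call $B$ {\em locally $\kappa$--narrow} if every
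nonzero element lies above a nonzero $\kappa$--narrow one. For
$\kappa=\aleph_0$ this means that $B$ is atomic.

\begin{lemma}\label{wellgen}
If $B$ is locally $\kappa$--narrow, then $\CT_B$ is well $\kappa$--generated.
\end{lemma}

\begin{proof}
Take the objects $\CO|_b$ with $b$ $\kappa$--narrow. Every element of $B$ is
a join of such elements. So these objects detect nonzero sheaves, and a map
induces surjections under all $\Hom(\CO|_b,-)$ exactly when it is an
epimorphism in $\CG_B$. Coproducts of epimorphisms are epimorphisms, so the
set is perfect. A section over $b$ of a coproduct lies in a finite
subcoproduct on each member of some antichain with join $b$. Hence $\CO|_b$
is $\kappa$--small.
\end{proof}

For a triangle $\Delta$ in $\CT_B$, let $Q(\Delta)$ be the cokernel in
$\CG_B$ of its first map $X_0\to X_1$. The following property of the exotic
triangulation is the source of our obstruction.

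\begin{lemma}\label{lift}
There is an additive functor $\Lambda$ from the category of triangles in
$\CT_B$ to $\CT_B$ such that, for the triangles with $2Q(\Delta)=0$, there is
a natural isomorphism $\Lambda(\Delta)/2\cong Q(\Delta)$.
\end{lemma}

\begin{proof}
The endomorphism $D=d+2$ of $X_0\oplus X_1\oplus X_2$ satisfies
$D^2=d^2+4d+4=0$. Put $\Lambda(\Delta)=\Ker D/\Img D$, computed in $\CG_B$.
The assignment $(x_0,x_1,x_2)\mapsto x_1$ induces a natural map
\[\nu:\Lambda(\Delta)/2\to Q(\Delta)/2.\]

For an elementary triangle, $D$ is the endomorphism
$(a,b)\mapsto(2a,a+2b)$ of $Z\oplus Z$. Its kernel and its image both consist
of the pairs $(2b,b)$, so $\Lambda$ vanishes. For $E(X)$, the kernel of $D$
consists of the triples whose entries agree modulo $2X$, and the image
consists of the triples in $2X$ with sum zero. Hence
$(x_0,x_1,x_2)\mapsto x_0+x_1+x_2$ gives $\Lambda(E(X))\cong X$, and $\nu$
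becomes the identity of $X/2$. Thus $\Lambda$ takes values in $\CT_B$.

Finally, if $\Delta=E(X)\oplus C$ and $2Q(\Delta)=0$, then $Q(C)$ is an
object of $\CT_B$ killed by $2$. So $Q(C)=0$ and $\nu$ is invertible.
\end{proof}

\section{Localizations and small objects}

Let $V$ be the set of the seven nonempty subsets of $\{1,2,3\}$. We identify
them with vectors having entries $0$ and $1$, and write $i$ for $\{i\}$. The
points and the lines of the Fano plane are both indexed by $V$, the point $v$
lying on the line $l$ when $|l\cap v|$ is even. It is classical that this
configuration forces $2=0$. We need that fact in the following form.

\begin{lemma}\label{fano}
In an additive category with $4=0$, let $s_v:X\to M$ and $f_l:M\to X$, for
$v,l\in V$, be maps such that
\[s_v\equiv\sum_{i\in v}s_i,\qquad f_l\equiv\sum_{i\in l}f_i,\qquad
f_is_i\equiv1_X\quad(i=1,2,3).\]
If $f_ls_v=0$ whenever $|l\cap v|$ is even, then $2\cdot1_X=0$.
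\end{lemma}

\begin{proof}
The composite $(f_l-\sum_{i\in l}f_i)(s_v-\sum_{j\in v}s_j)$ is divisible by
$4$, hence zero. Expanding it and dropping the terms with disjoint indices,
we get
\[f_ls_v=\sum_{i\in l\cap v}(f_ls_i+f_is_v-f_is_i).\]
Each composite on the right is congruent to $1_X$, so twice it equals
$2\cdot1_X$. Add these equations over the nine pairs $(l,v)$ with
$|l\cap v|=2$. The left side is zero. On the right, each of the nine terms
$f_ls_i$ with $i\in l$ and $|l|\geq2$ occurs twice, and so does each of the
nine terms $f_is_v$ with $i\in v$ and $|v|\geq2$. Each of the three terms
$f_is_i$ occurs six times. Thus $0=(18+18-18)1_X=2\cdot1_X$.
\end{proof}

A {\em node} is a function $t:\xi\to\{0,1\}$ with $\xi<\kappa$, and
$|t|=\xi$ is its length. A {\em branch} is a function
$\eta:\kappa\to\{0,1\}$. Let $J$ be the set of branches, and $[t]$ the set of
branches extending $t$.

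\begin{lemma}\label{baire}
There is a map $J\to V$, $\eta\mapsto v_\eta$, with the following property.
For every function $n:J\to\kappa$ there is a node $t$ such that, for each
$v\in V$, some $\eta\in[t]$ satisfies $v_\eta=v$ and $n(\eta)\leq|t|$.
\end{lemma}

\begin{proof}
Give $J=\F_2^\kappa$ the topology with basic open sets $[t]$, and call a set
meagre if it is a union of $\kappa$ nowhere dense sets. No $[t]$ is meagre.
Indeed, we may extend $t$ in $\kappa$ steps, avoiding one nowhere dense set
at each step and taking unions at limit steps, since $\kappa$ is regular.

The quotient of $J$ by the sequences of bounded support has infinite
dimension. Choose a linear surjection $w:J\to\F_2^3$ vanishing on these
sequences. Put $v_\eta=w(\eta)$ if $w(\eta)\neq0$, and choose $v_\eta$
arbitrarily otherwise. For any node $t$, the map $w$ is still surjective on
the sequences which vanish below $|t|$. So for each $v\in V$ the set $[t]$ is
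covered by eight translates of $[t]\cap w^{-1}(v)$, and this intersection is
not meagre. Consequently, for some $\alpha_v<\kappa$, the set
\[\{\eta\in w^{-1}(v)\mid n(\eta)\leq\alpha_v\}\]
is dense in some $[t']\subseteq[t]$. Apply this to the seven elements of $V$
in turn, each time starting from the node just found. Any extension of the
last node whose length exceeds all $\alpha_v$ is as required.
\end{proof}

\begin{proposition}\label{obstruction}
Let $\CS$ be a triangulated category with coproducts, and let
$F:\CS\to\CT_B$ be a triangulated functor preserving coproducts. Let
$x\in\CS$ be $\kappa$--small and let $(b_\xi)_{\xi<\kappa}$ be an antichain
in $B$. Suppose that there are maps $i_\xi:y_\xi\to x$ such that $F(i_\xi)$
is an isomorphism of $F(y_\xi)$ onto $F(x)|_{b_\xi}$. Then
$F(x)|_{b_\xi}=0$ for some $\xi$.
\end{proposition}

\begin{proof}
{\em Step 1: some triangles in $\CS$.} Fix the map $\eta\mapsto v_\eta$ of
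Lemma \ref{baire}. With $t$ running over all nodes, put
\[P=\coprod_{\eta\in J}x\ \oplus\ \coprod_ty_{|t|}^3,\qquad
W=\coprod_{\eta\in J,\ \xi<\kappa}y_\xi.\]
Define $r:W\to P$ as follows. On the summand $(\eta,\xi)$ it has two
components: the map $i_\xi$ into the summand indexed by $\eta$, and the map
$-v_\eta:y_\xi\to y_\xi^3$ into the summand indexed by the node $\eta|_\xi$.

For $l\in V$, let $J_l$ be the set of branches with $|l\cap v_\eta|$ odd, and
put
\[P_l=\coprod_{\eta\in J_l}x\ \oplus\ \coprod_ty_{|t|},\qquad
W_l=\coprod_{\eta\in J_l,\ \xi<\kappa}y_\xi.\]
Define $r_l:W_l\to P_l$ in the same way, with $-1$ in place of $-v_\eta$.
Choose triangles
\begin{align*}
\Gamma&=\bigl(x\xrightarrow{\ 2\ }x\longrightarrow x'\longrightarrow
\Sigma x\bigr),\\
\Delta&=\bigl(P\oplus W\xrightarrow{(2,r)}P\longrightarrow C\longrightarrow
\Sigma(P\oplus W)\bigr),\\
\Delta_l&=\bigl(P_l\oplus W_l\xrightarrow{(2,r_l)}P_l\xrightarrow{\ g_l\ }C_l
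\longrightarrow\Sigma(P_l\oplus W_l)\bigr).
\end{align*}
For every branch $\eta$, the inclusions of the $\eta$--th copy of $x$ into
$P\oplus W$ and into $P$ extend to a morphism $\sigma_\eta:\Gamma\to\Delta$.

Let $p_l:P\to P_l$ be the identity on the copies of $x$ indexed by $J_l$,
zero on the other copies, and the row vector $l:y_{|t|}^3\to y_{|t|}$ at
every node. Let $w_l:W\to W_l$ be the projection. By the definition of $J_l$
we have $p_lr=r_lw_l+2z_l$ for some $z_l:W\to P_l$. Hence the maps
\[\begin{pmatrix}p_l&z_l\\0&w_l\end{pmatrix}:P\oplus W\to P_l\oplus W_l
\qquad\text{and}\qquad p_l:P\to P_l\]
extend to a morphism $\phi_l:\Delta\to\Delta_l$.

{\em Step 2: the choice of a node.} Let $\eta\notin J_l$. The first two
components of $\phi_l\sigma_\eta$ vanish. So its third component is killed by
the last map of $\Delta_l$, and we may write
\[\phi_l\sigma_\eta=(0,0,g_lu_{l,\eta})\qquad\text{with}\qquad
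u_{l,\eta}:x'\to P_l.\]
The object $x'$ is $\kappa$--small, being the cone of a map between
$\kappa$--small objects \cite[Lemma 4.1.4]{N}. Thus $u_{l,\eta}$ factors
through a subcoproduct of $P_l$ indexed by fewer than $\kappa$ nodes and
branches. These branches belong to $J_l$, so they differ from $\eta$. Since
$\kappa$ is regular, there is $n(\eta)<\kappa$ such that all these nodes have
length less than $n(\eta)$, and all these branches differ from $\eta$ below
$n(\eta)$. We choose $n(\eta)$ to work for all $l$ with $\eta\notin J_l$.

Lemma \ref{baire} gives a node $t$, say of length $\xi$, and for each
$v\in V$ a branch $\eta(v)\in[t]$ with $v_{\eta(v)}=v$ and
$n(\eta(v))\leq\xi$. We shall prove that $F(x)|_{b_\xi}=0$ for this $\xi$.

{\em Step 3: the Fano plane at this node.} The functor $G=F(-)|_{b_\xi}$ is
triangulated and preserves coproducts. Put $X=G(x)$. We have $G(y_\zeta)=0$
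for $\zeta\neq\xi$, and we identify $G(y_\xi)$ with $X$ through $G(i_\xi)$.
Then
\[Q(G\Gamma)=X/2,\qquad Q(G\Delta)=\coprod_{|t'|=\xi}(X/2)^3,\]
and $Q(G\sigma_{\eta(v)})$ is the map $v:X/2\to(X/2)^3$ into the summand
indexed by $t$.

Let $q_l:G(P_l)\to X$ be the identity on the copies of $X$ indexed by $t$ and
by the branches in $J_l\cap[t]$, and zero on the other summands. Then
$q_lG(r_l)=0$, so the maps $(q_l,0)$ and $q_l$ extend to a morphism of
triangles $\rho_l:G\Delta_l\to E(X)$. The map $Q(\rho_l\circ G\phi_l)$ is the
projection onto the summand indexed by $t$, followed by
$l:(X/2)^3\to X/2$.

Suppose that $|l\cap v|$ is even. Then $\eta(v)\notin J_l$, and by Step 2 the
map $u_{l,\eta(v)}$ factors through a subcoproduct which involves neither $t$
nor any branch in $[t]$. So $q_lG(u_{l,\eta(v)})=0$, and therefore
\[\rho_l\circ G\phi_l\circ G\sigma_{\eta(v)}
=\bigl(0,0,2q_lG(u_{l,\eta(v)})\bigr)=0.\]

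Now apply the functor $\Lambda$ of Lemma \ref{lift}. By Lemma \ref{tb}, we
may identify both $\Lambda(G\Gamma)$ and $\Lambda(E(X))$ with $X$, compatibly
with their reductions $X/2$. Put
\[M=\Lambda(G\Delta),\qquad s_v=\Lambda(G\sigma_{\eta(v)}),\qquad
f_l=\Lambda(\rho_l\circ G\phi_l).\]
We have computed the reductions of $s_v$ and $f_l$ above. By Lemma \ref{tb},
they give the congruences required in Lemma \ref{fano}. Moreover $f_ls_v=0$
whenever $|l\cap v|$ is even. Hence $2X=0$, and so $X=0$.
\end{proof}

\begin{remark}
Gluing along the branches of a tree, in order to defeat a family of maps with
small supports, is a familiar device of set--theoretic algebra. Step 1 is
modelled on the tree modules of \cite{Sa}, and Step 2 on the Black Box
arguments described in \cite{GT}. The proof does not use the octahedral axiom
in $\CS$.
\end{remark}

\begin{theorem}\label{main}
For a complete Boolean algebra $B$ and a regular cardinal $\kappa$ the
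following are equivalent:
\begin{itemize}
\item[{\rm(i)}] $\CT_B$ is a localization of a well $\kappa$--generated
triangulated category.
\item[{\rm(ii)}] $\CT_B$ is well $\kappa$--generated.
\item[{\rm(iii)}] $B$ is locally $\kappa$--narrow.
\end{itemize}
\end{theorem}

\begin{proof}
Lemma \ref{wellgen} gives (iii)$\Rightarrow$(ii), and (ii)$\Rightarrow$(i) is
trivial.

Assume (i), and let $F:\CS\to\CT_B$ be the quotient functor. It preserves
coproducts \cite[Corollary 3.2.11]{N}. Let $0\neq a\in B$. The kernel of
$F(-)|_a$ is a proper localizing subcategory of $\CS$, so there is a
$\kappa$--small object $x$ with $F(x)|_a\neq0$. By Lemma \ref{tb}, $F(x)$ has
a summand $\CO|_b$ with $0\neq b\leq a$.

Suppose that there is an antichain $(b_\xi)_{\xi<\kappa}$ below $b$. Then all
the sheaves $F(x)|_{b_\xi}$ are nonzero. Like every map in a Verdier
quotient, the inclusion $F(x)|_{b_\xi}\to F(x)$ is an isomorphism followed by
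$F(i_\xi)$, for some map $i_\xi:y_\xi\to x$ in $\CS$. This contradicts
Proposition \ref{obstruction}. Hence $b$ is $\kappa$--narrow.
\end{proof}

\begin{corollary}\label{hierarchy}
For every regular cardinal $\kappa$ there is a well $\kappa^+$--generated
triangulated category which is not a localization of any well
$\kappa$--generated triangulated category. In particular, there is a well
$\aleph_1$--generated triangulated category which is not a localization of a
compactly generated one.
\end{corollary}

\begin{proof}
Let $B$ be the algebra of regular open subsets of the product space
$\kappa^{\N}$, where $\kappa$ is discrete. The space has a basis consisting
of $\kappa$ clopen sets, so every element of $B$ is $\kappa^+$--narrow. Every
nonempty open set contains $\kappa$ disjoint nonempty clopen sets, so no
nonzero element is $\kappa$--narrow. Apply Theorem \ref{main} to $\kappa^+$
and to $\kappa$.
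\end{proof}

\begin{remark}
These categories are not huge in the sense of \cite{M}. By Lemma \ref{tb},
$\CT_B$ consists of the projective objects of $\CG_B$, and there are enough
of them. So $\A(\CT_B)\simeq\CG_B$ is a Grothendieck category, and it is a
localization of a module category by the classical Gabriel--Popescu theorem.
Corollary \ref{hierarchy} shows that this property does not pass from the
abelianization to the triangulated category.
\end{remark}

\section{Triangulated categories with prescribed compact objects}

For a well $\kappa$--generated category $\CS$, let $\CS^\kappa$ be the
subcategory of {\em$\kappa$--compact} objects. It is the smallest thick
subcategory containing the generators and closed under $\kappa$--coproducts.
It is essentially small and consists of $\kappa$--small objects \cite{K,N}.
As in \cite{M}, let $\A_\kappa(\CS)$ be the category of contravariant
functors from $\CS^\kappa$ to abelian groups which send $\kappa$--coproducts
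to products. The restricted Yoneda functor $\CS\to\A_\kappa(\CS)$ preserves
coproducts; see \cite[Section 6.2]{N} or \cite[Section 2]{M}. We use this to
produce functors to which Proposition \ref{obstruction} applies.

\begin{lemma}\label{criterion}
A candidate triangle $\Delta$ in $\CT_B$ is a triangle if and only if it is
an exact complex in $\CG_B$ and satisfies:
\begin{itemize}
\item[$(*)$] For all $b\in B$, $x_0\in X_0(b)$ and $x_1\in X_1(b)$ with
$dx_0=2x_1$, there is $x_2\in X_2(b)$ with $dx_1=2x_2$ and $dx_2=2x_0$.
\end{itemize}
\end{lemma}

\begin{proof}
Condition $(*)$ says that every commutative square from the first map of
$E(\CO|_b)$ to the first map of $\Delta$ extends to a morphism. So both
conditions are necessary. Conversely, let $\Delta'\cong E(X)\oplus C$ be a
triangle with the same first map as $\Delta$. The identity square extends to
a morphism $\Delta'\to\Delta$. On $E(X)$ this follows from $(*)$ and Lemma
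\ref{tb}. On $C$ it follows from exactness and projectivity, as in the proof
of Proposition \ref{triang}. The morphism is invertible by the five lemma.
\end{proof}

\begin{lemma}\label{extend}
Let $\CS$ be well $\kappa$--generated. Every triangulated functor
$F_0:\CS^\kappa\to\CT_B$ preserving $\kappa$--coproducts extends to a
triangulated functor $F:\CS\to\CT_B$ preserving all coproducts.
\end{lemma}

\begin{proof}
For $z\in\CS$ the category $\CS^\kappa/z$ is filtered, because $\CS^\kappa$
is closed under finite sums and cones. Thus the sheaf
\[F(z)=\colim_{(c\to z)\in\CS^\kappa/z}F_0(c)\]
belongs to $\CT_B$. The functor $F$ extends $F_0$, and the isomorphism
$F_0\Sigma\cong F_0$ extends to $F$. For $M\in\CG_B$, the functor
$\CG_B(F_0(-),M)$ belongs to $\A_\kappa(\CS)$, and
\[\CG_B(F(z),M)\cong
\Hom\bigl(\CS(-,z)|_{\CS^\kappa},\CG_B(F_0(-),M)\bigr).\]
Hence $F$ preserves coproducts.

Let $z_0\to z_1\to z_2\to\Sigma z_0$ be a triangle. We check the conditions
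of Lemma \ref{criterion} for its image. It suffices to solve the equations
locally, since solutions can be glued along an antichain. Let $x_0,x_1$ be as
in $(*)$. Locally they come from sections of $F_0(c_0)$ and $F_0(c_1)$, for
some maps $c_0\to z_0$ and $c_1\to z_1$ with $\kappa$--compact sources.
Moving $c_1$ forward in $\CS^\kappa/z_1$, we may assume that $c_0\to z_1$
factors through $c_1$ and, locally again, that $dx_0=2x_1$ already holds in
$F_0(c_1)$. Complete $c_0\to c_1$ to a triangle, and the square to a morphism
of triangles. Since $F_0$ is triangulated, there is a solution $x_2$ in
$F_0(c_2)$, and we take its image in $F(z_2)$. The same argument for the
equation $dx_0=0$ gives exactness at $F(z_0)$. Exactness at the other places
follows by rotation.
\end{proof}

\begin{theorem}\label{noind}
\hfill
\begin{itemize}
\item[{\rm(a)}] For every regular cardinal $\kappa$ there is an essentially
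small triangulated category, with $\kappa$--coproducts and split idempotents,
which is not equivalent to $\CS^\kappa$ for any well $\kappa$--generated
category $\CS$.
\item[{\rm(b)}] Let $R$ be the countable ring of eventually constant
sequences in $\Z/4$. The finitely generated projective $R$--modules form a
triangulated category which admits no fully faithful triangulated functor
into the compact objects of a triangulated category with coproducts.
\end{itemize}
\end{theorem}

\begin{proof}
(a) Let $B$ be the power set of $\kappa$, so that $\CT_B$ consists of the
$\kappa$--indexed families of free $\Z/4$--modules. Let $\CF$ be the full
subcategory of summands of $\kappa$--coproducts of copies of $\CO$. It is
essentially small, exotic and closed under $\kappa$--coproducts. If
$\CF\simeq\CS^\kappa$, then Lemma \ref{extend} extends the inclusion
$\CF\to\CT_B$ to $\CS$. The object $x=\CO$ and its summands
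$y_\xi=\CO|_{\{\xi\}}$ contradict Proposition \ref{obstruction}.

(b) The category $\CF$ in question is exotic, because $R$ is free over $\Z/4$
and $R/2$ is von Neumann regular. Suppose that it has such an embedding, and
let $\CS$ be the localizing subcategory generated by the image. Then $\CS$ is
compactly generated. Since idempotents split in $\CF$, the compact objects of
$\CS$ are those of $\CF$ \cite[Lemma 4.4.5]{N}. Let $B$ be the power set of
$\N$, and let $e_n\in R$ be the idempotent supported at $n$. The additive
functor $\CF\to\CT_B$, $P\mapsto(e_nP)_{n\in\N}$, is triangulated. We
conclude as in (a), with $x=R$ and $y_n=e_nR$.
\end{proof}

We turn to uniqueness. Schlichting \cite{Sc} observed that $\Z/4$ and
$\F_2[\varepsilon]/(\varepsilon^2)$ have equivalent stable module categories;
the corresponding models are compared in \cite{Sc,DS}. We show that, after
spreading these rings over a convergent sequence, the triangulated categories
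themselves become different.

Let $k$ be one of the two rings, and let $\pi$ be $2$ or $\varepsilon$
respectively. Let $R$ be the ring of eventually constant sequences in $k$.
Its maximal ideals correspond to the points $n\in\N\cup\{\infty\}$, and all
its local rings are $k$. Thus an $R$--module $M$ is flat exactly when
\[H(M)=\Ker(\pi:M\to M)/\pi M\]
vanishes. The Boolean ring $\bar R=R/\pi$ does not depend on $k$. It is
hereditary, since each of its ideals is principal or is a direct sum of
minimal ideals. Let $\CK_k$ be the homotopy category of acyclic complexes of
projective $R$--modules. It is an algebraic triangulated category with
coproducts. We write $Z^iP$ for the cycles of a complex $P$, and put
\[x=\bigl(\cdots\xrightarrow{\pi}R\xrightarrow{\pi}R\xrightarrow{\pi}\cdots
\bigr),\qquad h=\CK_k(x,-).\]

\begin{lemma}\label{kk}
The object $x$ is a compact generator of $\CK_k$, and $h(P)\cong H(Z^0P)$.
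The triangulated category of compact objects of $\CK_k$ does not depend on
$k$. For every $\bar R$--module $N$ we can choose $P_N\in\CK_k$ with
$h(P_N)=N$, so that every map $N\to N'$ is induced by a map $P_N\to P_{N'}$.
\end{lemma}

\begin{proof}
The complex $P$ is acyclic, and so is $\Hom_R(x,L)$ for every projective
module $L$. The usual comparison argument identifies $h(P)$ with the group of
maps $\bar R\cong Z^0x\to Z^0P$, modulo those which extend to $x^0=R$. This
group is $H(Z^0P)$, so $x$ is compact.

Note that $\Sigma x\cong x$. If $h(P)=0$, then all the modules $Z^iP$ are
flat. Hence $Z^iP/\pi$ embeds in $P^i/\pi$, and is projective over $\bar R$.
A flat module which is projective modulo a nilpotent ideal is projective. So
$P$ is contractible, and $x$ is a generator.

The endomorphism ring $\bar R$ of $x$ is von Neumann regular. Thus all maps
between summands of finite sums of copies of $x$ are split. These summands
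form a thick subcategory, which is therefore the subcategory of compact
objects. It is equivalent to the category of finitely generated projective
$\bar R$--modules. Its suspension is $\bar R$--linear and fixes $x$, so it is
isomorphic to the identity, and its triangles are the contractible ones. This
description does not involve $k$.

Finally, $h$ restricts to an equivalence from the summands of coproducts of
copies of $x$ to the projective $\bar R$--modules. Realize a projective
resolution $0\to N_1\to N_0\to N\to0$ by a map between such summands, and let
$P_N$ be its cone. Since $h\Sigma\cong h$, we get $h(P_N)=N$. A map $N\to N'$
lifts to the resolutions, and hence to the cones.
\end{proof}

\begin{lemma}\label{natlift}
Let $k=\Z/4$, and suppose that the suspension of $\CK_k$ is isomorphic to the
identity functor. Then for every $\bar R$--module $N$ we can choose a flat
$R$--module $\tilde N$ with $\tilde N/2=N$, so that every map $N\to N'$ lifts
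to a map $\tilde N\to\tilde N'$.
\end{lemma}

\begin{proof}
A chain map $P\to\Sigma P'$ induces a map $Z^0P\to Z^1P'$. Pull back the
extension $0\to Z^0P'\to P'^0\to Z^1P'\to0$ along it. Null--homotopic maps
give split extensions, so we obtain a homomorphism
\[\CK_k(P,\Sigma P')\to\Ext^1_R(Z^0P,Z^0P'),\]
which is natural for chain maps in both variables. A natural isomorphism
$\theta:1\to\Sigma$ therefore provides, for every $P$, an extension
\[0\to Z^0P\to Y_P\to Z^0P\to0.\]
Every chain map $f:P\to P'$ gives a morphism of these extensions which is
$Z^0f$ at both ends.

Let $d$ be the composite $Y_P\to Z^0P\to Y_P$, and let $L_P$ be the homology
of $Y_P$ for the differential $d+2$. This differential induces $2$ on both
copies of $Z^0P$. So there is an exact sequence
\[h(P)\xrightarrow{\partial}h(P)\to L_P\to h(P)\xrightarrow{\partial}h(P),\]
and every chain map $f$ gives a morphism of such sequences which is $h(f)$ on
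the terms $h(P)$.

The only unit of $\bar R$ is $1$, so $\theta_x$ is the obvious isomorphism.
Thus $Y_x=R$ and $d=2$, whence $L_x=R$ and $\partial=0$ for $P=x$. Every
element of $h(P)$ is the image of $1\in h(x)$ under some chain map $x\to P$.
Hence $\partial=0$ for all $P$. Multiplication by $2$ on $L_P$ now induces a
map from the quotient $h(P)$ to the submodule $h(P)$. It is the identity for
$P=x$, and so for all $P$. Therefore $L_P$ is flat and $L_P/2=h(P)$. Take
$\tilde N=L_{P_N}$, with $P_N$ as in Lemma \ref{kk}.
\end{proof}

\begin{theorem}\label{nounique}
The compactly generated algebraic triangulated categories $\CK_{\Z/4}$ and
$\CK_{\F_2[\varepsilon]/(\varepsilon^2)}$ are not equivalent, although their
triangulated subcategories of compact objects are equivalent.
\end{theorem}

\begin{proof}
In view of Lemma \ref{kk}, it is enough to show that the suspension is
isomorphic to the identity in exactly one of them.

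Let $k=\F_2[\varepsilon]/(\varepsilon^2)$, so that $\bar R$ is a subring of
$R$. For $P\in\CK_k$ there is a natural, degreewise split exact sequence
\[0\to P\to R\otimes_{\bar R}P\to P\to0,\]
whose maps are $p\mapsto\varepsilon\otimes p+1\otimes\varepsilon p$ and the
multiplication. The middle term is an acyclic complex of projectives with
flat cycles, so it vanishes in $\CK_k$. Hence the connecting map
$P\to\Sigma P$ is a natural isomorphism.

Let $k=\Z/4$, and suppose that $\Sigma\cong1$. Choose a sequence
$(l_n)_{n\in\N}$ in $V$ taking every value infinitely often. For $v\in V$
define $a_v\in\F_2^{\N}$ by $a_v(n)=|l_n\cap v|\bmod2$, and consider the
submodules
\[N^v=\bar Ra_v\ \subseteq\ N=\bar Ra_1+\bar Ra_2+\bar Ra_3\ \subseteq\
\F_2^{\N}.\]
The stalk of $N$ is $\F_2$ at each $n\in\N$, and has the basis $a_1,a_2,a_3$
at $\infty$. By Lemma \ref{natlift}, the inclusions lift to maps
$\tilde N^v\to\tilde N$ of flat modules. Choose a lift $\tilde a_v$ of $a_v$
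in the image of $\tilde N^v$. The stalk $\tilde N_\infty$ is free on
$\tilde a_1,\tilde a_2,\tilde a_3$, so in this stalk we have
\[\tilde a_v=\sum_{i=1}^3s_{v,i}\,\tilde a_i,\qquad\text{with }
s_v\in(\Z/4)^3\text{ and }s_v\equiv v.\]
These seven equations hold at all but finitely many $n$. For $l\in V$ choose
such an $n$ with $l_n=l$, and let $f_l:(\Z/4)^3\to\tilde N_n\cong\Z/4$ send
the $i$--th basis vector to $\tilde a_i$. Then $f_l\equiv l$, and $f_l(s_v)$
is the image of $\tilde a_v$ in $\tilde N_n$. If $|l\cap v|$ is even, then
the stalk of $N^v$ at $n$ is zero. So is that of $\tilde N^v$, and hence
$f_l(s_v)=0$. Lemma \ref{fano} gives $2=0$ in $\Z/4$, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CNS} A. Canonaco, A. Neeman, P. Stellari, {\em Metrics on
triangulated categories and their enhancements}, preprint (2026),
arXiv:2607.12865.

\bibitem{CS} J. D. Christensen, N. P. Strickland, {\em Phantom maps and
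homology theories}, Topology {\bf37} (1998), 339--364.

\bibitem{DS} D. Dugger, B. Shipley, {\em A curious example of
triangulated-equivalent model categories which are not Quillen equivalent},
Algebr. Geom. Topol. {\bf9} (2009), 135--166.

\bibitem{GT} R. G\"obel, J. Trlifaj, {\em Approximations and Endomorphism
Algebras of Modules}, 2nd ed., De Gruyter, Berlin, 2012.

\bibitem{H} A. Heider, {\em Two results from Morita theory of stable model
categories}, preprint (2007), arXiv:0707.0707.

\bibitem{K} H. Krause, {\em On Neeman's well generated triangulated
categories}, Doc. Math. {\bf6} (2001), 121--126.

\bibitem{L} J. Lurie, {\em Higher Algebra}, book manuscript, 2017.

\bibitem{Ma} H. R. Margolis, {\em Spectra and the Steenrod Algebra},
North-Holland, Amsterdam, 1983.

\bibitem{M} G. C. Modoi, {\em A representability theorem for some huge
abelian categories}, Homology Homotopy Appl. {\bf14} (2012), no. 2, 23--36.

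\bibitem{MSS} F. Muro, S. Schwede, N. Strickland, {\em Triangulated
categories without models}, Invent. Math. {\bf170} (2007), 231--241.

\bibitem{N} A. Neeman, {\em Triangulated Categories}, Annals of Mathematics
Studies {\bf148}, Princeton University Press, Princeton, NJ, 2001.

\bibitem{P} M. Porta, {\em The Popescu--Gabriel theorem for triangulated
categories}, Adv. Math. {\bf225} (2010), 1669--1715.

\bibitem{RV} A. Rizzardo, M. Van den Bergh, {\em A $k$-linear triangulated
category without an enhancement}, Ann. of Math. {\bf191} (2020), 393--437.

\bibitem{Sa} J. \v Saroch, {\em On the non-existence of right almost split
maps}, Invent. Math. {\bf209} (2017), 463--479.

\bibitem{Sc} M. Schlichting, {\em A note on $K$-theory and triangulated
categories}, Invent. Math. {\bf150} (2002), 111--116.

\bibitem{Sw} S. Schwede, {\em The stable homotopy category is rigid}, Ann. of
Math. {\bf166} (2007), 837--863.

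\end{thebibliography}
\end{document}
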